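\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}

\title{Flows and branching for one-dimensional equations\\ with measure drift and fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the equation $dX_t=b(X_t)dt+dB_t$, where $b$ is a finite signed measure on $\R$ and $B$ is a fractional Brownian motion with Hurst parameter $H<1/2$. We prove that path-by-path solutions always exist, and that the solution starting from a given point is almost surely unique, with no adaptedness assumption. We then find the threshold for uniqueness from all initial points simultaneously. The solutions form a flow of homeomorphisms if $|b|$ belongs to the Besov space $\mathcal B^{1-1/(2H)}_{2,\infty}$. For a class of drifts below this regularity, solutions coalesce, and they branch from exceptional initial points. In particular, the skew fractional Brownian motion generates a flow if and only if $H\leqslant 1/3$, and all drifts in $L^p(\R)$ generate a flow if and only if $p\geqslant 2H/(1-H)$. The proofs rest on a deterministic construction of local times along paths of finite variation and on a bound for the mean derivative of the regularised flow.
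\end{abstract}

\section{Introduction}

This paper concerns the scalar equation
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+dB_t,
\end{equation}
in which $B$ is a fractional Brownian motion (fBm) with Hurst parameter $H$ and $b$ is a measure. The main example is $b=a\delta_0$, which defines the skew fBm. Uniqueness can be asked for in three increasingly strong senses: among adapted solutions, among all solutions driven by a typical trajectory of $B$ from a given point, or for a typical trajectory and all initial points at once.

For Brownian motion, Davie \cite{Davie} proved uniqueness among all solutions when $b$ is bounded. For $b=a\delta_0$, Harrison and Shepp \cite{HS} showed that there is a unique strong solution if $|a|\leqslant1$ and none if $|a|>1$. Skew Brownian motions coalesce \cite{BBKM}, and uniqueness fails at exceptional initial data \cite{BK}.

For $H<1/2$ the noise regularises more. Catellier and Gubinelli \cite{CG} obtained path-by-path uniqueness and a flow for drifts of H\"older regularity greater than $1-1/(2H)$, which covers finite measures when $H<1/4$; see also \cite{ABP}. Anzeletti, Richard and Tanr\'e \cite{ART} constructed path-by-path and weak solutions for nonnegative finite measures when $H<\sqrt2-1$, and proved pathwise uniqueness when $H\leqslant1/4$. Butkovsky, L\^e and Mytnik \cite{BLMy} extended weak existence to $H<1/2$ and strong well-posedness to $H<(\sqrt{13}-3)/2$. The uniqueness theory of Butkovsky and Mytnik \cite{BM} works above the regularity $1/2-1/(2H)$, which for a Dirac mass means $H<1/3$.

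The closest result on simultaneous uniqueness is due to Butkovsky, L\^e and Matsuda \cite{BLMa}, who treat integrable drifts in any dimension. For time-independent $b\in L^p(\R)$, their condition is $p>2H/(1-H)$, that is $H<1/3$ when $p=1$. It is stronger than the scaling condition and enters their proof through Girsanov's theorem. In the negative direction, Hess-Childs and Rowan \cite{HR} showed that the exponent of \cite{CG} is sharp for time-dependent drifts in dimension two.

\medskip

Our first result, Theorem~\ref{thm:wp}, extends the path-by-path existence and the uniqueness results of \cite{ART} for measures to the whole range $H<1/2$. Uniqueness holds among all solutions from a given point, adapted or not.

The main results are Theorems~\ref{thm:flow} and~\ref{thm:branch}, which show that a transition takes place inside this range. If $|b|\in\mathcal B^{1-1/(2H)}_{2,\infty}$, then almost surely exactly one solution passes through each point of space-time. This includes all finite measures for $H\leqslant1/3$, and the endpoint $p=2H/(1-H)$ left out in \cite{BLMa}. Below this regularity, Dirac masses, Cantor measures and power singularities all produce coalescence and branching. Thus in dimension one the exponent in \cite{BLMa} cannot be lowered.

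\paragraph{Structure of the paper.}
Section~\ref{sec:main} contains the statements. Local times and solutions are constructed in Section~\ref{sec:exist}, and uniqueness from a given point is proven in Section~\ref{sec:unique}. Sections~\ref{sec:flow} and~\ref{sec:branch} treat the two sides of the threshold. The corollaries are derived in Section~\ref{sec:cor}. A Gaussian computation is deferred to Appendix~\ref{app}.

\subsection{Notations and definitions}

\paragraph{Various notations.}
We fix $H\in(0,1/2)$, set
\[
\alpha:=\tfrac12-H,
\]
and work on the time interval $[0,1]$. We write $f_{s,t}=f_t-f_s$ and $D(y,r)=[y-r,y+r]$. Unless stated otherwise, $b$ is a finite signed measure, and $\|b\|=|b|(\R)$. Positive constants $C,c$ may change from line to line. They may depend on $H$, on a bound for $\|b\|$, and on the data in the assumptions in force.

An inequality containing $\vep$ is claimed for every small $\vep>0$, with constants depending on $\vep$. The letter $R$ denotes a random variable $R\geqslant1$ with finite moments of all orders. It may change from line to line and has the same dependencies as $C$. It never depends on the solution, on the times, or on the scales $h,\eta,\zeta$ used below.

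\paragraph{Gaussian semigroup.}
Let $g_t$ be the centred Gaussian density of variance $t$. We set $G_tf=g_t*f$ and $b^\eta=G_{\eta^2}b$ for $\eta\in(0,1/2]$.

\paragraph{Local times.}
A continuous path $X$ has a \emph{continuous local time} if there is a continuous map $(s,t,y)\mapsto L^X_{s,t}(y)$ such that $\int_s^tf(X_r)dr=\int f(y)L^X_{s,t}(y)dy$ for all bounded measurable $f$. The function $L^X_{s,t}$ vanishes outside $X([s,t])$.

\paragraph{Weights and correlations.}
Define
\begin{gather*}
\psi(y)=(1+|y|)^{-2},\qquad \psi_h(y)=\psi(h^{-H}y),\qquad m_h(x)=\int\psi_h(y-x)\,|b|(dy),\\
Q_b(r)=\iint\one_{\{|y-y'|\leqslant r\}}\,|b|(dy)\,|b|(dy').
\end{gather*}
We have
\begin{equation}\label{eq:psi}
\psi(y+a)\leqslant(1+|a|)^2\psi(y),\qquad \psi(y)\psi(y')\leqslant4\psi(y-y')\big(\psi(y)+\psi(y')\big).
\end{equation}
By the first inequality, $\int\psi((y-x)/r)|b|(dy)$ increases by at most a constant factor when $x$ is moved by $O(r)$, or when $b$ is replaced by $b^\eta$ with $\eta\leqslant r$. We use this without further mention. Moreover,
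\begin{equation}\label{eq:Q}
\sup_{a\in\R}\iint\psi\Big(\frac{y-y'+a}{r}\Big)|b|(dy)|b|(dy')\leqslant C\,Q_b(r).
\end{equation}
Indeed, with $q_j=|b|([jr,(j+1)r))$, the integral is at most $C\sum_{j,j'}\psi(j-j'+a/r)q_jq_{j'}\leqslant C\sum_jq_j^2$.

\section{Main results}\label{sec:main}

\subsection{Definitions of solution}

\begin{definition}\label{def:sol}
Fix a trajectory of $B$ and a compact interval $I\subset[0,1]$. A continuous path $X:I\to\R$ is a \emph{solution} to \eqref{eq:sde} if it has a continuous local time and
\[
X_{s,t}=\int_\R L^X_{s,t}(y)\,b(dy)+B_{s,t}\qquad\text{for all }s<t\text{ in }I.
\]
\end{definition}

\begin{remark}\label{rem:def}
By Lemma~\ref{lem:LT} below, almost surely every continuous $X$ such that $X-B$ has finite variation has a continuous local time. So the requirement on the local time is no restriction. If $b$ is a function, Definition~\ref{def:sol} describes exactly the solutions of the integral equation with $\int_I|b(X_r)|dr<\infty$. The proof of that lemma also shows that $\int L^X_{s,t}\,db$ is the limit of the dyadic Riemann sums that define the nonlinear Young integral in \cite{ART,CG}.
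\end{remark}

\begin{definition}
Equation \eqref{eq:sde} \emph{generates a flow} if, almost surely, for every $(s,x)\in[0,1]\times\R$ there is exactly one solution on $[0,1]$ with $X_s=x$. It \emph{branches} if, almost surely, there are two solutions on $[0,1]$ with $X_0=X'_0$ and $X_1\neq X_1'$.
\end{definition}

In the first case, the maps $X_s\mapsto X_t$ are increasing bijections of $\R$, hence homeomorphisms.

\subsection{Existence and uniqueness results}

\begin{theorem}\label{thm:wp}
Let $H<1/2$.
\begin{enumerate}
\item Almost surely, for every finite signed measure $b$ and every $(s,x)\in[0,1]\times\R$, there is a solution on $[0,1]$ with $X_s=x$.
\item Fix $b$ and $(s,x)$. Almost surely, there is only one solution $X^{s,x}$ on $[s,1]$ starting from $x$. It is adapted to the completed filtration of $B$. If $\Phi^\eta$ is the flow of \eqref{eq:sde} with drift $b^\eta$, then $\EE|X^{s,x}_t-\Phi^\eta_{s,t}(x)|\leqslant C\eta^{\alpha/5}$.
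\end{enumerate}
\end{theorem}

The next two theorems involve the following condition, for some $d\in[0,1)$:
\begin{equation}\label{eq:upper}
Q_b(r)\leqslant Cr^d\qquad\text{for all }r>0.
\end{equation}
Every finite measure satisfies it with $d=0$. Since $\|G_{r^2}|b|\|_{L^2}^2$ is comparable to $r^{-1}Q_b(r)$, it says that $|b|\in\mathcal B^{(d-1)/2}_{2,\infty}$. The value $d=3-1/H$ corresponds to the regularity $1-1/(2H)$.

\begin{theorem}\label{thm:flow}
If $b$ satisfies \eqref{eq:upper} and $H\leqslant\frac1{3-d}$, then \eqref{eq:sde} generates a flow. In particular this holds for every finite signed measure when $H\leqslant1/3$.
\end{theorem}

For the converse we need a lower bound that matches \eqref{eq:upper}: there is a finite nonnegative measure $\nu\neq0$ such that
\begin{equation}\label{eq:lower}
|b|(D(y,2r))^2\geqslant r^d\,\nu(D(y,r))\qquad\text{for all }y\in\R,\ r\in(0,1].
\end{equation}

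\begin{theorem}\label{thm:branch}
Let $b$ be nonnegative or nonpositive and satisfy \eqref{eq:upper} and \eqref{eq:lower}. Let $\frac1{3-d}<H<\frac12$.
\begin{enumerate}
\item Fix $x\in\R$ and let $X=X^{0,x}$. Almost surely on the event $\{\int L^X_{0,1}\,d\nu>0\}$, all solutions starting in some neighbourhood of $x$ take the value $X_1$ at time $1$.
\item Equation \eqref{eq:sde} branches.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $H<1/2$. In each of the following cases, \eqref{eq:sde} generates a flow if $H\leqslant H_c$ and branches if $H>H_c$.
\begin{enumerate}
\item $b=a\delta_0$ with $a\neq0$, or any finite measure of constant sign with an atom: $H_c=\frac13$.
\item $b\neq0$ is finite and nonnegative, with $cr^d\leqslant b(D(y,r))\leqslant Cr^d$ for $y\in\operatorname{supp}b$ and $r\leqslant1$, where $d\in(0,1)$: $H_c=\frac1{3-d}$.
\item $b(y)=|y|^{-q}\one_{\{|y|\leqslant1\}}$ with $q\in(\frac12,1)$: $H_c=\frac1{1+2q}$.
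\end{enumerate}
Moreover, let $p\in[1,\infty]$. If $p\geqslant\frac{2H}{1-H}$, then \eqref{eq:sde} generates a flow for every $b\in L^p(\R)$. Otherwise it branches for some $b\in L^p(\R)$.
\end{corollary}

In \cite[Def.~2.4]{ART}, a weak solution with drift $b\in\mathcal B^\beta_{p,\infty}$ is an adapted process $X=X_0+K+B$ such that $\int_0^\cdot b_n(X_r)dr\to K$ uniformly in probability. This is required for all smooth bounded $b_n$ that are bounded in $\mathcal B^\beta_{p,\infty}$ and converge to $b$ in $\mathcal B^{\beta'}_{p,\infty}$ for every $\beta'<\beta$. For this notion we obtain the following.

\begin{corollary}\label{cor:strong}
Let $H<1/2$. For every finite signed measure $b$, viewed in $\mathcal B^0_{1,\infty}$, the process $X^{0,x}$ is a strong solution. For every nonnegative measure $b\in\mathcal B^\beta_{p,\infty}$, pathwise uniqueness holds and every weak solution is strong.
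\end{corollary}

\begin{remark}
When $H<1/2$, the weak solutions of \cite[Th.~2.5]{ART} are therefore strong and unique. We do not claim a necessary and sufficient condition for an individual measure to generate a flow. The null sets in our uniqueness statements depend on $b$.
\end{remark}

\subsection{Organisation of the proofs}

As in \cite{ART}, we exploit the finite variation of $X-B$. We construct the local time of $B+Y$ by dyadic sewing, simultaneously for all continuous $Y$ of finite variation; adapted $Y$ were treated in \cite{BLMy}. Counting the nonzero terms in such sums is an idea used by Bass and Burdzy \cite{BB} for Brownian local times on H\"older curves. Here the count is bounded by the local time under construction, and this closes the estimate for all $H<1/2$.

The probabilistic input is Lemma~\ref{lem:mean}: the derivative $J^\eta$ of the regularised flow has conditional mean close to $1$, uniformly in $\eta$. Its proof removes the drift on a short time interval, in the spirit of Fournier and Printems \cite{FP}, and uses a Cameron--Martin shift. Uniqueness follows by telescoping along the flow, as in Shaposhnikov's proof \cite{Sha} of Davie's theorem, applied to the largest and the smallest solution.

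Time reversal exchanges branching and coalescence, so it is enough to study the distance $Z$ between two given solutions. For Theorem~\ref{thm:flow} we show that $|\log J^\eta|$ is, over short times, only a small multiple of $\log(1/\eta)$. The approximation error is a power of $\eta$, so $Z$ cannot vanish. For Theorem~\ref{thm:branch} we bound a discrete quadratic variation of $Z$ from above using Lemma~\ref{lem:mean}, and from below by a Gaussian computation. The two bounds are compatible only if little local time is spent while $Z$ is small and positive.

\section{Local times and existence of solutions}\label{sec:exist}

\subsection{Local times along paths of finite variation}

The fBm has a continuous local time, and for all $s<t$ in $[0,1]$ and $y,y'\in\R$,
\begin{equation}\label{eq:B}
|B_{s,t}|\leqslant R(t-s)^{H-\vep},\qquad |L^B_{s,t}(y)-L^B_{s,t}(y')|\leqslant R(t-s)^{1-\frac{3H}2-\vep}|y-y'|^{\frac12}.
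\end{equation}
The second bound comes from the estimate
\[
\|L^B_{s,t}(y)-L^B_{s,t}(y')\|_{L^n(\Omega)}\leqslant C_n(t-s)^{1-H(1+\beta)}|y-y'|^\beta,\qquad 0<\beta<\tfrac{1-H}{2H}\wedge1,
\]
see \cite[Lemma 8.12]{Xiao} and \cite[Section 4.3]{ART}. Take $\beta$ slightly above $1/2$ and apply the two-parameter Kolmogorov theorem \cite[Th.~3.1]{HuLe} on $[0,1]\times[j,j+1]$. This gives constants $R_j$ whose moments are bounded uniformly in $j\in\mathbb Z$, and $\sum_jR_j\one_{\{\|B\|_\infty\geqslant|j|-1\}}$ has all moments. We work on the event of full probability where \eqref{eq:B} holds for every $\vep$.

\begin{lemma}\label{lem:LT}
Let $Y$ be continuous on $[s,t]$ with total variation $v<\infty$, and let $h=t-s$. Then $B+Y$ has a continuous local time, and
\begin{align}
\|L^{B+Y}_{s,t}\|_\infty&\leqslant Rh^{-\vep}\big(h^{1-H}+h^{2\alpha}v\big),\label{eq:LT1}\\
\|L^{B+Y}_{s,t}-L^B_{s,t}(\cdot-Y_s)\|_\infty&\leqslant Rh^{-\vep}\big(h^{\frac{1-H}2+\alpha}v^{\frac12}+h^{2\alpha}v\big).\label{eq:LT2}
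\end{align}
The function $L^{B+Y}_{s,t}$ is H\"older continuous, with an exponent depending only on $H$ and a norm bounded in terms of $R$ and $v$. If $Y^k\to Y$ uniformly with bounded variations, then $L^{B+Y^k}_{s,t}\to L^{B+Y}_{s,t}$ uniformly.
\end{lemma}

\begin{proof}
Take $\vep\leqslant\alpha/3$ and $R$ as in \eqref{eq:B}. Let $h_n=2^{-n}h$ and $t_i=s+ih_n$. Let $Y^{(n)}$ be the step function equal to $Y_{t_i}$ on $[t_i,t_{i+1})$. The occupation density of $B+Y^{(n)}$ on $[s,t]$ is
\[
L^n(y)=\sum_iL^B_{t_i,t_{i+1}}(y-Y_{t_i}).
\]
Set $\ell_n=\|L^n\|_\infty$. Since $L^B_{s,t}$ vanishes outside an interval of length $Rh^{H-\vep}$, \eqref{eq:B} gives $\ell_0\leqslant R^{3/2}h^{1-H-3\vep/2}$. If $u_i$ is the midpoint of $[t_i,t_{i+1}]$, then
\[
L^{n+1}(y)-L^n(y)=\sum_i\big(L^B_{u_i,t_{i+1}}(y-Y_{u_i})-L^B_{u_i,t_{i+1}}(y-Y_{t_i})\big).
\]
When the $i$-th term is nonzero, one of the paths $B+Y^{(n)}$, $B+Y^{(n+1)}$ stays in $D(y,Rh_n^{H-\vep})$ during $[u_i,t_{i+1})$. So the number $N$ of nonzero terms satisfies
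\[
Nh_n/2\leqslant2Rh_n^{H-\vep}(\ell_n+\ell_{n+1}).
\]
By \eqref{eq:B} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:selfbound}
\|L^{n+1}-L^n\|_\infty\leqslant\sup_yRh_n^{1-\frac{3H}2-\vep}\sqrt{Nv}\leqslant2R^{\frac32}h_n^{\alpha-\frac{3\vep}2}v^{\frac12}\big(\sqrt{\ell_n}+\sqrt{\ell_{n+1}}\big).
\end{equation}
The left side is at least $|\ell_{n+1}-\ell_n|$. Hence $|\sqrt{\ell_{n+1}}-\sqrt{\ell_n}|\leqslant2R^{3/2}h_n^{\alpha-3\vep/2}v^{1/2}$, and
\[
\sup_n\sqrt{\ell_n}\leqslant CR^{\frac32}h^{-\frac{3\vep}2}\big(h^{\frac{1-H}2}+h^\alpha v^{\frac12}\big).
\]
Inserting this in \eqref{eq:selfbound}, we see that $L^n$ converges uniformly, with error at most $C(R,v)2^{-n\alpha/2}$. The limit is a continuous occupation density of $B+Y$ on $[s,t]$, and it satisfies \eqref{eq:LT1} and \eqref{eq:LT2}. Joint continuity follows from additivity in time and from \eqref{eq:LT1} on subintervals. Finally, $L^n$ is continuous as a function of $Y$, and it is $\frac12$-H\"older in $y$ with constant $2^nR$. Together with the rate of convergence, this gives the last two claims.
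\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
Let $X$ be a solution on $I$ and $h\in(0,1]$. If $[s,t]\subset I$ and $t-s\leqslant2h$, then $|X_{s,t}|\leqslant Rh^{H-\vep}$ and, for all $y$,
\begin{align}
L^X_{s,t}(y)&\leqslant Rh^{1-H-\vep}\,\psi_h(y-X_s),\label{eq:size}\\
|L^X_{s,t}(y)-L^B_{s,t}(y-X_s+B_s)|&\leqslant Rh^{1-H+\alpha-\vep}\,\psi_h(y-X_s).\label{eq:freeze}
\end{align}
If $\bar X$ is a convex combination of two solutions on $I$ and $(t_i)$ is a grid of step $h$ in $I$, then
\begin{equation}\label{eq:count}
\sup_y\sum_i\psi_h(y-\bar X_{t_i})\leqslant Rh^{H-1-\vep},\qquad\sum_im_h(\bar X_{t_i})^2\leqslant Rh^{H-1-\vep}Q_b(h^H).
\end{equation}
\end{lemma}

\begin{proof}
The variation of $X-B$ on $[s,t]$ is at most $\|b\|\,\|L^X_{s,t}\|_\infty$. So the last term of \eqref{eq:LT1} can be absorbed in the left side when $\|b\|R(t-s)^\alpha\leqslant1/2$. Any interval splits into at most $1+(2\|b\|R)^{1/\alpha}$ such pieces. Thus both $\|L^X_{s,t}\|_\infty$ and the variation are at most $Rh^{1-H-\vep}$, and the bound on $X_{s,t}$ follows.

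With \eqref{eq:LT2}, we get \eqref{eq:size} and \eqref{eq:freeze} without the factor $\psi_h$. This factor may be inserted because the left sides vanish when $|y-X_s|>Rh^{H-\vep}$.

By \eqref{eq:LT1}, the local time of $\bar X$ on $I$ is bounded by $R$. By \eqref{eq:psi}, $\psi_h(y-\bar X_{t_i})\leqslant Rh^{-\vep}\psi_h(y-\bar X_r)$ for $r\in[t_i,t_{i+1}]$. Therefore
\[
\sum_i\psi_h(y-\bar X_{t_i})\leqslant1+Rh^{-1-\vep}\int_I\psi_h(y-\bar X_r)\,dr\leqslant Rh^{H-1-\vep}.
\]
The second part of \eqref{eq:count} follows from the first, \eqref{eq:psi} and \eqref{eq:Q}.
\end{proof}

\subsection{Existence and extremal solutions}

\begin{proof}[Proof of Theorem~\ref{thm:wp}(a)]
Let $X^\eta$ be the classical solution on $[0,1]$ with drift $b^\eta$ and $X^\eta_s=x$. By Lemma~\ref{lem:LT} it is a solution in the sense of Definition~\ref{def:sol}. As $\|b^\eta\|\leqslant\|b\|$, Lemma~\ref{lem:apriori} shows that the paths $X^\eta-B$ are equicontinuous with bounded variations. Along a sequence $\eta\to0$, $X^\eta$ converges uniformly to some $X$. By Lemma~\ref{lem:LT},
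\[
\int L^{X^\eta}_{u,t}\,db^\eta=\int G_{\eta^2}L^{X^\eta}_{u,t}\,db\longrightarrow\int L^X_{u,t}\,db,
\]
so $X$ is a solution.
\end{proof}

The same argument shows that the solutions on $I$ whose initial value lies in a given compact set form a compact subset of $\mathcal C(I)$. Solutions can be concatenated, so each of them extends to $[0,1]$.

\begin{lemma}\label{lem:extremal}
Among the solutions on $[s,1]$ starting from $x$, there is a largest one and a smallest one. Both are adapted to the completed filtration of $B$.
\end{lemma}

\begin{proof}
Let $X,X'$ be two such solutions and enumerate the components of $\{X'>X\}$. The path equal to $X'$ on the first $k$ components and to $X$ elsewhere is a solution, by concatenation. These paths converge pointwise to $X\vee X'$, which is a solution by compactness. Taking successive maxima along a dense sequence of solutions gives a largest solution $\overline X$.

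Since solutions extend, $\overline X_t>a$ if and only if some solution on $[s,t]$ starting from $x$ ends above $a$. By Lemma~\ref{lem:LT}, a continuous path $X$ is a solution on $[s,t]$ if and only if $X-B$ has finite variation and $\int_s^rb^{1/k}(X_u)du\to X_{s,r}-B_{s,r}$ for all rational $r\in[s,t]$. This is a Borel condition on $(X,B|_{[s,t]})$. Its projection is analytic, hence universally measurable, so $\overline X$ is adapted. The smallest solution is treated in the same way.
\end{proof}

\section{Uniqueness from a given initial point}\label{sec:unique}

Our statements depend only on the law of $B$. We may therefore use the representation
\[
B_t=\int_{-\infty}^t\big(k(t-r)-k(-r)\big)\,dW_r,\qquad k(r)=c_Hr^{H-\frac12}\one_{\{r>0\}},
\]
where $W$ is a two-sided Brownian motion. Let $(\F_t)$ be the augmented filtration of its increments and $\EE^t=\EE[\,\cdot\mid\F_t]$. Set
\[
\tilde B_t=\int_0^tk(t-r)\,dW_r,\qquad\sigma_t^2=\operatorname{Var}\tilde B_t=ct^{2H}.
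\]
We shall consider noises of the form $N=\phi+\tilde B$, with $\phi$ deterministic, continuous and $\phi_0=0$. This class has two stability properties.
\begin{itemize}
\item Conditionally on $\F_s$, both $B_{s,s+\cdot}$ and $N_{s,s+\cdot}$ are of this form, with an $\F_s$-measurable $\phi$. So an estimate that is uniform in $\phi$ and in the initial point also holds for the fBm, conditionally on $\F_s$ and with an $\F_s$-measurable initial point.
\item If $\xi=\int_0^\infty e\,dW$ with $e\in L^2(\R_+)$, then by the Cameron--Martin theorem the density $\exp(\xi-\frac12\EE\xi^2)$ replaces $\phi$ by $\phi+k*e$.
\end{itemize}
For either noise, $N$ or $B$, we denote by $\Phi^\eta_{s,t}$ the flow with drift $b^\eta$ and by
\[
J^\eta_{s,t}(x)=\partial_x\Phi^\eta_{s,t}(x)=\exp\int_s^t(b^\eta)'(\Phi^\eta_{s,r}(x))\,dr
\]
its derivative. Constants never depend on $\phi$, $x$ or $\eta$.

\subsection{Estimates on the regularised flow}

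The first lemma uses It\^o's formula along the conditional expectations of the noise, a device developed in \cite{VZ}.

\begin{lemma}\label{lem:density}
Let $X_t=\Phi^\eta_{0,t}(x)$ be driven by $N$, with $0<t\leqslant1$, and set $\xi_{u,t}=\int_0^u(k(t-r)-k(u-r))dW_r$. For $f\in\mathcal C_b^\infty$,
\begin{equation}\label{eq:ito}
\EE f(X_t)=G_{\sigma_t^2}f(x+\phi_t)+\int_0^t\EE\big[b^\eta(X_u)\,(G_{\sigma^2_{t-u}}f)'(X_u+\phi_{u,t}+\xi_{u,t})\big]du.
\end{equation}
For every measurable $f\geqslant0$ and every Wiener integral $\xi=\int_0^\infty e\,dW$,
\begin{equation}\label{eq:density}
\EE\big[f(X_t)\exp(\xi-\tfrac12\EE\xi^2)\big]\leqslant Ct^{-H}\|f\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $t$, the process
\[
\hat X_u=X_u+\phi_{u,t}+\xi_{u,t}=x+\phi_t+\int_0^ub^\eta(X_r)dr+\int_0^uk(t-r)dW_r,\qquad u\in[0,t],
\]
is a semimartingale with bracket $\sigma_t^2-\sigma^2_{t-u}$. It\^o's formula for $G_{\sigma^2_{t-u}}f(\hat X_u)$ gives \eqref{eq:ito}. Consequently $X_t$ has a density bounded by
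\[
Ct^{-H}+C\int_0^t(t-u)^{-2H}\,\EE|b^\eta(X_u)|\,du.
\]
The bounded function $t\mapsto\EE|b^\eta(X_t)|$ is at most $\|b\|$ times this quantity. As $2H<1$, the singular Gr\"onwall lemma gives $\EE|b^\eta(X_t)|\leqslant Ct^{-H}$. This proves \eqref{eq:density} for $\xi=0$. The general case follows since the bound is uniform in $\phi$.
\end{proof}

\begin{lemma}\label{lem:mean}
For the noise $N$ and $t\leqslant1$,
\begin{equation}\label{eq:mean}
|\EE J^\eta_{0,t}(x)-1|\leqslant Ct^\alpha.
\end{equation}
For the noise $B$, if $[s,s+h]\subset[0,1]$ and $\eta\leqslant h^H$, then almost surely, for all $x$,
\begin{equation}\label{eq:meanloc}
|\EE^sJ^\eta_{s,s+h}(x)-1|\leqslant Rh^{-\vep}\big(h^{2\alpha}m_h(x)+h\big).
\end{equation}
\end{lemma}

\begin{proof}
We drop $\eta$ from $\Phi$ and $J$. Let $M=M(T)$ be the supremum of $\EE J_{0,t}(x)$ over $t\leqslant T$, $x$ and $\phi$. It is finite because $(b^\eta)'$ is bounded. Fix $t\leqslant T\leqslant 1$. For $\tau\in[0,t]$ set
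\[
u_\tau(x)=\EE\,\Phi_{\tau,t}(x+N_\tau),\qquad V_\tau(x)=\int_0^\tau|b^\eta(\Phi_{0,r}(x))|\,dr.
\]
Then $u_t'=1$, and $u_\tau'(x)\to u_0'(x)=\EE J_{0,t}(x)$ as $\tau\to0$. Conditioning on $\F_\tau$ and using \eqref{eq:density}, we get
\begin{equation}\label{eq:u0}
0\leqslant u_\tau'\leqslant M,\qquad|u_\tau(x)-u_0(x)|\leqslant M\,\EE V_\tau(x)\leqslant CM\tau^{1-H}.
\end{equation}

Next we bound the higher derivatives of $u_\tau$. Let $e$ be the function $r^{\alpha}-(r-\tau)_+^{\alpha}$, normalised in $L^2(\R_+)$, and let $\xi=\int_0^\infty e\,dW$. The beta integral gives $(k*e)(r)=a\min(r/\tau,1)$, and scaling gives $a=c\tau^H$. Adding $y\,k*e$ to $N$ moves $N_\tau$ by $ay$ and leaves $\Phi_{\tau,t}$ unchanged. Hence
\[
u_\tau'(x+ay)=\EE\big[J_{\tau,t}(x+N_\tau)\,e^{y\xi-y^2/2}\big].
\]
Differentiate $n-1$ times at $y=0$. This produces a polynomial in $\xi$, whose absolute value is at most $C_n(e^{\xi-1/2}+e^{-\xi-1/2})$. Since $J>0$,
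\begin{equation}\label{eq:un}
a^{n-1}|u_\tau^{(n)}(x)|\leqslant C_n\big(u_\tau'(x+a)+u_\tau'(x-a)\big)\leqslant2C_nM.
\end{equation}

The interpolation inequality on $[-1,1]$ reads $|f'(0)|\leqslant C_n\|f\|_\infty^{1-1/n}(\|f\|_\infty+\|f^{(n)}\|_\infty)^{1/n}$. Apply it to
\[
f(y)=\frac{(u_\tau-u_{\tau/2})(x+\tau^Hy)}{M\tau^H}.
\]
By \eqref{eq:u0} and \eqref{eq:un}, the last factor is bounded by $C_n$. Summing over $\tau=t,t/2,t/4,\dots$ gives
\begin{equation}\label{eq:interp}
|\EE J_{0,t}(x)-1|\leqslant C_nM\sum_{\tau}\Big(\tau^{-H}\sup_{|x'-x|\leqslant\tau^H}\EE V_\tau(x')\Big)^{1-\frac1n}.
\end{equation}
For $n=2$ the right side is at most $CMt^\alpha$. Hence $M(T)\leqslant1+CM(T)T^\alpha$, and $M(T_0)\leqslant2$ for some $T_0>0$ depending only on $H$ and $\|b\|$. The chain rule and conditioning give $M(1)\leqslant2^{\lceil1/T_0\rceil}$. This proves \eqref{eq:mean}.

For the equation driven by $B$ from time $s$, \eqref{eq:size} gives $V_\tau(x')\leqslant R\tau^{1-H-\vep}m_h(x)$ whenever $\tau\leqslant h$ and $|x'-x|\leqslant h^H$. By Doob's inequality, $\sup_s\EE^sR$ has all moments. So the conditional form of \eqref{eq:interp} bounds the left side of \eqref{eq:meanloc} by $C_n(Rh^{2\alpha-\vep}m_h(x))^{1-1/n}$. It remains to use $y^{1-1/n}\leqslant h^{-1/n}(y+h)$ with $n$ large.
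\end{proof}

\subsection{Proof of Theorem~\ref{thm:wp}(b)}

We claim that every adapted solution $X$ on $[s,t]$ satisfies
\begin{equation}\label{eq:rate}
\EE|X_t-\Phi^\eta_{s,t}(X_s)|\leqslant C\eta^{\alpha/5}.
\end{equation}
Let $h=\eta^{1/4}$ and $t_i=(s+ih)\wedge t$. By the flow property,
\[
X_t-\Phi^\eta_{s,t}(X_s)=\sum_i\Big(\Phi^\eta_{t_{i+1},t}(X_{t_{i+1}})-\Phi^\eta_{t_{i+1},t}\big(\Phi^\eta_{t_i,t_{i+1}}(X_{t_i})\big)\Big).
\]
The flow is increasing. Conditioning on $\F_{t_{i+1}}$ and using \eqref{eq:mean}, we bound the $L^1$ norm of the $i$-th term by $C\,\EE|X_{t_{i+1}}-\Phi^\eta_{t_i,t_{i+1}}(X_{t_i})|$.

On $[t_i,t_{i+1}]$, \eqref{eq:freeze} compares the local times of both $X$ and $\Phi^\eta_{t_i,\cdot}(X_{t_i})$ with the same function $\ell=L^B_{t_i,t_{i+1}}(\cdot-X_{t_i}+B_{t_i})$. By \eqref{eq:B}, $\|G_{\eta^2}\ell-\ell\|_\infty\leqslant R\eta^{1/2}$. Thus
\[
|X_{t_{i+1}}-\Phi^\eta_{t_i,t_{i+1}}(X_{t_i})|\leqslant Rh^{1-H+\alpha-\vep}m_h(X_{t_i})+R\eta^{1/2}.
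\]
By \eqref{eq:count}, the sum over $i$ is at most $Rh^{\alpha-\vep}+R\eta^{1/4}$, which proves \eqref{eq:rate}.

Applying \eqref{eq:rate} to the two solutions of Lemma~\ref{lem:extremal} shows that they coincide almost surely. Every other solution lies between them. \qed

\begin{remark}\label{rem:order}
Suppose that the solution $X^{s,x}$ is unique. Any solution that meets it coincides with it afterwards, since the concatenation is a solution starting from $(s,x)$. In particular no solution crosses $X^{s,x}$. By compactness, solutions starting from $(s,x')$ converge uniformly to $X^{s,x}$ as $x'\to x$.
\end{remark}

\begin{remark}\label{rem:reverse}
The process $\hat B_t=B_{1-t}-B_1$ is a fBm. A path $X$ solves \eqref{eq:sde} on $[0,1]$ if and only if $X_{1-\cdot}$ solves the equation with drift $-b$ and noise $\hat B$. The assumptions of Theorems~\ref{thm:flow} and~\ref{thm:branch} are invariant under $b\mapsto-b$.
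\end{remark}

\section{Existence of a flow}\label{sec:flow}

In this section we assume \eqref{eq:upper} and $3-d\leqslant1/H$.

\begin{lemma}\label{lem:log}
For the noise $B$ and any $\F_s$-measurable $x$,
\[
\EE|\log J^\eta_{s,t}(x)|^2\leqslant C\big(1+(t-s)^{1-H}\log(1/\eta)\big)^2.
\]
\end{lemma}

\begin{proof}
Consider first the noise $N$ and $X_v=\Phi^\eta_{0,v}(x)$. We apply \eqref{eq:ito} at time $v$ with $f=(b^\eta)'$. The first term is at most $Cv^{-2H}$ in absolute value. In the second, $(G_{\sigma^2_{v-u}}f)'=g''_{\varsigma^2}*b$ with $\varsigma^2=\sigma^2_{v-u}+\eta^2$. By \eqref{eq:psi},
\[
|g''_{\varsigma^2}(y+\xi_{u,v})|\leqslant C\varsigma^{-3}\,\psi(y/\varsigma)\cosh(\xi_{u,v}/\varsigma).
\]
Moreover $\EE\xi_{u,v}^2\leqslant(v-u)^{2H}\leqslant C\varsigma^2$. We use \eqref{eq:density} with $\xi=\pm\xi_{u,v}/\varsigma$, and then \eqref{eq:Q} and \eqref{eq:upper}. The integrand in \eqref{eq:ito} is thus bounded in absolute value by
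\[
Cu^{-H}\varsigma^{-3}\iint\psi\Big(\frac{y-y'+\phi_{u,v}}{\varsigma}\Big)|b^\eta(y)|\,dy\,|b|(dy')\leqslant Cu^{-H}\varsigma^{d-3}\leqslant\frac{Cu^{-H}}{v-u+\eta^{1/H}}.
\]
Integrating over $0<u<v<t$ gives $|\EE\log J^\eta_{0,t}(x)|\leqslant C+Ct^{1-H}\log(1/\eta)$. Since $|\log J|\leqslant2J-\log J$, \eqref{eq:mean} yields the same bound for $\EE|\log J^\eta_{0,t}(x)|$.

We pass to the second moment by the John--Nirenberg argument; see \cite{Le} for its use in regularisation by noise. For the noise $B$, let $U_r=\log J^\eta_{s,r}(x)$. The first part gives
\[
\EE^r|U_t-U_r|\leqslant a:=C\big(1+(t-s)^{1-H}\log(1/\eta)\big),\qquad r\in[s,t].
\]
As $U$ is bounded and continuous, this extends to stopping times by discrete approximation. Let $\tau_j$ be the first time at which $|U|=4aj$. On $\{\tau_j\leqslant t\}$ we have $\EE[|U_{\tau_{j+1}\wedge t}-U_{\tau_j}|\mid\F_{\tau_j}]\leqslant2a$. Hence $\PP(\tau_{j+1}\leqslant t)\leqslant\frac12\PP(\tau_j\leqslant t)$, and $\EE U_t^2\leqslant Ca^2$.
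\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Fix $r\in[0,1)$ and $x<x'$, and let $Z=X^{r,x'}-X^{r,x}\geqslant0$. We first show that $Z$ almost surely does not vanish. For $r\leqslant s<t\leqslant1$, set
\[
Z^\eta=\Phi^\eta_{s,t}(X^{r,x'}_s)-\Phi^\eta_{s,t}(X^{r,x}_s),\qquad\bar U=\int_0^1|\log J^\eta_{s,t}(X^{r,x}_s+qZ_s)|\,dq.
\]
By Jensen's inequality, $Z^\eta\geqslant Z_se^{-\bar U}$. Let $\delta=\alpha/20$. On the event $\{Z_s\geqslant\eta^\delta,\ Z_t=0\}$, either $|Z^\eta-Z_t|\geqslant\eta^{2\delta}$ or $\bar U\geqslant\delta\log(1/\eta)$. By \eqref{eq:rate} and Lemma~\ref{lem:log}, this event has probability at most
\[
C\eta^{2\delta}+C\Big(\frac1{\log(1/\eta)}+(t-s)^{1-H}\Big)^2.
\]
Letting $\eta\to0$ gives $\PP(Z_s>0,\ Z_t=0)\leqslant C(t-s)^{2-2H}$. Summing over a partition of $[r,1]$ into $n$ equal intervals, we get $\PP(Z_1=0)\leqslant Cn^{2H-1}\to0$. By Remark~\ref{rem:order}, $Z>0$ on $[r,1]$ almost surely.

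We may assume that this property, and uniqueness from $(r,x)$, hold for all rational $r,x,x'$. Let $X,X'$ be any two solutions on $[0,1]$ with $X_s<X'_s$, and let $t>s$. Choose rationals $r\in[s,t)$ and $x,x'$ with $X_r<x<x'<X'_r$. By Remark~\ref{rem:order},
\[
X_t\leqslant X^{r,x}_t<X^{r,x'}_t\leqslant X'_t.
\]
So two solutions that differ at some time differ at all later times. By Remark~\ref{rem:reverse}, they also differ at all earlier times. Together with Theorem~\ref{thm:wp}(a), this proves the theorem.
\end{proof}

\section{Coalescence and branching}\label{sec:branch}

We work under the assumptions of Theorem~\ref{thm:branch} and set
\[
\lambda=\frac1H-1\in(1,2),\qquad\theta=2-\lambda-d=3-d-\frac1H\in(0,1).
\]
Fix $x<x'\leqslant x+1$. Let $X=X^{0,x}$, $Z=X^{0,x'}-X\geqslant0$ and $A_t=\int L^X_{0,t}\,d\nu$. Constants do not depend on $x,x'$. In this section $h$ is a negative power of $2$ and $t_i=ih$.

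\subsection{An upper bound on the fluctuations of the distance}

Let $\Theta(\rho)=\rho-1-\log\rho\geqslant0$. For $\zeta\in(0,1]$, define
\[
\rho_i=\frac{\zeta+Z_{t_{i+1}}}{\zeta+Z_{t_i}},\qquad S(h)=\sum_{0\leqslant i<1/h}\EE\,\Theta(\rho_i).
\]

\begin{lemma}\label{lem:S}
We have $S(h)\leqslant C\log(2/\zeta)\,h^{-H\theta-\vep}$.
\end{lemma}

\begin{proof}
Let $a_i=|\EE^{t_i}\rho_i-1|$. By \eqref{eq:rate}, $Z_{t_{i+1}}$ is the $L^1$ limit of $Z_{t_i}\int_0^1J^\eta_{t_i,t_{i+1}}(X_{t_i}+qZ_{t_i})\,dq$ as $\eta\to0$. So Lemma~\ref{lem:mean} gives
\[
a_i\leqslant Ch^\alpha,\qquad a_i\leqslant Rh^{-\vep}\Big(h^{2\alpha}\int_0^1m_h(X_{t_i}+qZ_{t_i})\,dq+h\Big).
\]
By \eqref{eq:count} and \eqref{eq:upper},
\[
\sum_i\EE a_i^2\leqslant Ch^{-\vep}\big(h^{4\alpha+H-1+dH}+h\big)\leqslant Ch^{-H\theta-\vep}.
\]
The logarithms in $S(h)$ telescope, which gives the rough bound $S(h)\leqslant Ch^{-1}+\log(2/\zeta)$.

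To improve it, we compare two successive scales. We have
\[
\Theta(\rho)+\Theta(\rho')-\Theta(\rho\rho')=-(\rho-1)(\rho'-1).
\]
Also $\Theta(\rho)\geqslant(\sqrt\rho-1)^2$, so that $|\rho-1|\leqslant\Theta(\rho)+2\Theta(\rho)^{1/2}$. Conditioning on $\F_{t_{2j+1}}$, we obtain for any $\delta>0$
\[
S(h)-S(2h)\leqslant\sum_j\EE\big[|\rho_{2j}-1|\,a_{2j+1}\big]\leqslant(Ch^\alpha+\delta)S(h)+C\delta^{-1}h^{-H\theta-\vep}.
\]
Choose $\delta$ and $h_0$ such that $1-Ch_0^\alpha-\delta\geqslant2^{-H\theta}$. For $h\leqslant h_0$, it follows that
\[
h^{H\theta}S(h)\leqslant(2h)^{H\theta}S(2h)+Ch^{-\vep}.
\]
We iterate this inequality and use the rough bound at the scales above $h_0$.
\end{proof}

\subsection{Local time spent at a given distance}

\begin{proposition}\label{prop:occ}
For $h$ small enough and $\zeta=h^{1/2}$,
\[
\EE\int_0^1\one_{\{\zeta/2\leqslant Z_t\leqslant\zeta\}}\,dA_t\leqslant Ch^{\alpha\theta/4}.
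\]
\end{proposition}

\begin{proof}
Note that $\zeta/h^H=h^{1-H}/\zeta=h^\alpha$. Let $\Omega_h$ be the event that $|Z_{s,t}|\leqslant\zeta/4$ whenever $|t-s|\leqslant2h$. By \eqref{eq:size} and Markov's inequality, $\PP(\Omega_h^{\mathsf c})\leqslant C_nh^n$ for every $n$. For $1\leqslant i<1/h$, define
\begin{gather*}
E_i=\{\zeta/4\leqslant Z_{t_{i-1}}\leqslant2\zeta\},\qquad\ell_i(y)=L^B_{t_i,t_{i+1}}(y-X_{t_{i-1}}+B_{t_{i-1}}),\\
F_i=\int\big(\ell_i(y-Z_{t_{i-1}})-\ell_i(y)\big)\,b(dy),\qquad\Sigma=\sum_i\EE[\one_{E_i}F_i^2].
\end{gather*}

\emph{Step 1: upper bound on $\Sigma$.}
Apply \eqref{eq:freeze} to both solutions, on $[t_{i-1},t_{i+1}]$ and on $[t_{i-1},t_i]$. On $E_i$ this gives
\[
|Z_{t_i,t_{i+1}}-F_i|\leqslant Rh^{1-H+\alpha-\vep}m_h(X_{t_{i-1}}).
\]
By \eqref{eq:count} and \eqref{eq:upper}, the squares of these errors sum to at most $Rh^{1-H+2\alpha+dH-\vep}=R\zeta^2h^{-H\theta-\vep}$. On $E_i\cap\Omega_h$ we have $|\rho_i-1|\leqslant1/4$ and $Z_{t_i}\leqslant3\zeta$, so $Z_{t_i,t_{i+1}}^2\leqslant C\zeta^2\Theta(\rho_i)$. The contribution of $\Omega_h^{\mathsf c}$ is smaller than any power of $h$. Lemma~\ref{lem:S} yields
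\begin{equation}\label{eq:Sigmaup}
\Sigma\leqslant C\zeta^2h^{-H\theta-\vep}=C\zeta^{2-\theta}h^{\alpha\theta-\vep}.
\end{equation}

\emph{Step 2: lower bound on $\Sigma$.}
Conditionally on $\F_{t_{i-1}}$, the process $N_r=h^{-H}B_{t_{i-1},t_{i-1}+hr}$ has the form $\phi+\tilde B$. Here $\phi$ is a Gaussian process, smooth on $(0,\infty)$, whose law does not depend on $i$ or $h$. So $P_i=1+\sup_{[1,2]}(|\phi|+|\phi'|)$ has moments bounded uniformly in $i,h$, and $\|\max_iP_i\|_{L^n(\Omega)}\leqslant C_nh^{-\vep}$.

If $\ell$ is the local time of $N$ on $[1,2]$, then $\ell_i(y)=h^{1-H}\ell(h^{-H}(y-X_{t_{i-1}}))$. With $p_u$ and $p_{u,v}$ the conditional densities of $N_u$ and $(N_u,N_v)$, we have
\[
\EE^{t_{i-1}}\ell(y)=\int_1^2p_u(y)\,du,\qquad\EE^{t_{i-1}}[\ell(y)\ell(y')]=\int_1^2\!\!\int_1^2p_{u,v}(y,y')\,du\,dv.
\]
These identities hold for all $y,y'$. This follows by mollification and dominated convergence, because $\|\ell\|_\infty$ is square integrable and $p_{u,v}\leqslant C|u-v|^{-H}$.

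Since $b$ has constant sign, $b\otimes b=|b|\otimes|b|$. We apply Lemma~\ref{lem:gauss} with $z=h^{-H}Z_{t_{i-1}}$ and set $\zeta_*=h^{H+2\alpha/3}$. On $E_i$ we get
\begin{align*}
\EE^{t_{i-1}}F_i^2\geqslant{}&c\,\zeta^\lambda\,\EE^{t_{i-1}}\int\ell_i(y)\,|b|(D(y,\zeta))\,|b|(dy)\\
&-CP_i^5h^{1-H}\zeta^2\iint\psi_h(y-X_{t_{i-1}})\,(\zeta_*+|y-y'|)^{\lambda-2}\,|b|(dy)|b|(dy').
\end{align*}
By \eqref{eq:upper} and a dyadic decomposition, $\iint(\zeta_*+|y-y'|)^{\lambda-2}|b|(dy)|b|(dy')\leqslant C\zeta_*^{-\theta}$. By \eqref{eq:count}, the expected sum of the negative terms is thus at most $Ch^{-\vep}\zeta^2\zeta_*^{-\theta}=C\zeta^{2-\theta}h^{\alpha\theta/3-\vep}$.

For the positive term, let $r=\zeta/4$ and $y_j=2jr$, $j\in\mathbb Z$. The intervals $D(y_j,r)$ cover $\R$, and each point lies in at most three of the $D(y_j,2r)$. Hence, by \eqref{eq:lower},
\[
\int\ell_i(y)\,|b|(D(y,\zeta))\,|b|(dy)\geqslant\frac13\sum_j|b|(D(y_j,2r))^2\min_{D(y_j,2r)}\ell_i\geqslant c\,\zeta^d\int\min_{D(y,\zeta)}\ell_i\ \nu(dy).
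\]
Since $\lambda+d=2-\theta$, comparison with \eqref{eq:Sigmaup} gives
\begin{equation}\label{eq:minl}
\EE\sum_i\one_{E_i}\int\min_{D(y,\zeta)}\ell_i\ \nu(dy)\leqslant Ch^{\alpha\theta/3-\vep}.
\end{equation}

\emph{Step 3: conclusion.}
The function $\ell_i$ vanishes outside $D(X_{t_{i-1}},Rh^{H-\vep})$. So \eqref{eq:B} and \eqref{eq:freeze} give
\[
L^X_{t_i,t_{i+1}}(y)\leqslant\min_{D(y,\zeta)}\ell_i+Rh^{1-H+\alpha/2-\vep}\psi_h(y-X_{t_{i-1}}).
\]
With \eqref{eq:count} and \eqref{eq:minl}, we obtain $\EE\sum_i\one_{E_i}A_{t_i,t_{i+1}}\leqslant Ch^{\alpha\theta/4}$. On $\Omega_h$, if $Z_t\in[\zeta/2,\zeta]$ for some $t\in[t_i,t_{i+1}]$, then $E_i$ holds. The remaining terms $\EE A_h$ and $\EE[A_1\one_{\Omega_h^{\mathsf c}}]$ are at most $Ch^{1/2}$ by \eqref{eq:size}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:branch}}

(a) Sum the bound of Proposition~\ref{prop:occ} over $h=2^{-j}$, $j\geqslant n$. For large $n$, uniformly in $x'$,
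\[
\EE\int_0^1\one_{\{0<Z_t\leqslant2^{-n/2}\}}\,dA_t\leqslant C2^{-n\alpha\theta/4}.
\]
Take $x'=x+1/k$, and let $E$ be the event that $X_1^{0,x+1/k}>X_1$ for all $k\geqslant1$. On $E$, Remark~\ref{rem:order} shows that $0<Z\leqslant2^{-n/2}$ on $[0,1]$ for all large $k$. By Fatou's lemma, $\EE[A_1\one_E]\leqslant C2^{-n\alpha\theta/4}$ for all large $n$. So $A_1=0$ almost surely on $E$.

The reflection $y\mapsto-y$ gives the same conclusion for $x-1/k$. Thus, almost surely on $\{A_1>0\}$, we have $X_1^{0,x-1/k}=X_1=X_1^{0,x+1/k}$ for some $k$. By Remark~\ref{rem:order}, every solution starting in $D(x,1/k)$ ends at $X_1$.

(b) Let $y_0\in\operatorname{supp}\nu$. The function $L^B_{0,h}$ has integral $h$, and its support has length at most $Rh^{H-\vep}$. So its maximum is at least $R^{-1}h^{1-H+\vep}$. On the other hand, \eqref{eq:freeze} gives, for all rational $x$,
\[
L^{X^{0,x}}_{0,h}(y_0)\geqslant L^B_{0,h}(y_0-x)-Rh^{1-H+\alpha-\vep}.
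\]
Almost surely, the right side is positive for some small $h$ and some rational $x$. By continuity of the local time, $\int L^{X^{0,x}}_{0,1}d\nu>0$ for this $x$. By (a), there are almost surely two solutions with different initial values and the same value at time $1$. We apply this to the drift $-b$ and the noise $\hat B$, and conclude by Remark~\ref{rem:reverse}. \qed

\section{Proofs of the corollaries}\label{sec:cor}

We first remove the finiteness assumption on $b$. Let $b$ be a signed Radon measure with $\sup_y|b|(D(y,1))<\infty$, and let $b_{(n)}$ be its restriction to $[-n,n]$. A path with values in $[-n,n]$ is a solution for $b$ if and only if it is one for $b_{(n)}$. So uniqueness statements pass from the measures $b_{(n)}$ to $b$.

While a solution for $b_{(n)}$ stays in an interval of length $2$, it solves an equation whose drift has mass bounded independently of $n$ and of the interval. By Lemma~\ref{lem:apriori}, the time it needs to travel a distance $1$ is bounded below independently of $n$. Hence a solution for $b_{(n)}$ through a given point is a solution for $b$ when $n$ is large. Thus Theorem~\ref{thm:wp}, without the rate of convergence, holds for $b$. So does Theorem~\ref{thm:flow}, provided each $b_{(n)}$ satisfies its assumption.

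\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
We check \eqref{eq:upper} and \eqref{eq:lower}. In case (a), take $d=0$ and $\nu=b(\{y_0\})^2\delta_{y_0}$, where $y_0$ is an atom. In case (b), \eqref{eq:upper} is immediate, and we take $\nu=cb$: if $D(y,r)$ meets the support, then $b(D(y,2r))\geqslant cr^d$. In case (c), for $r\leqslant1$,
\[
Q_b(r)\leqslant b(D(0,3r))^2+Cr\int_{|y|>2r}|y|^{-2q}dy\leqslant Cr^{2-2q},
\]
and we take $d=2-2q$ and $\nu=c\delta_0$.

Let $p_0=\max(1,\frac{2H}{1-H})<2$ and $b\in L^p(\R)$ with $p\geqslant p_0$. Then $b_{(n)}\in L^{p_0}$, and Young's inequality gives \eqref{eq:upper} for $b_{(n)}$ with $d=2-2/p_0$. Since $3-d\leqslant1/H$, the equation generates a flow. If $1\leqslant p<\frac{2H}{1-H}$, choose $q\in(\frac{1-H}{2H},\frac1p)$ in (c). This drift belongs to $L^p(\R)$, and $H>\frac1{1+2q}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
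Let $b$ be finite and $X=X^{0,x}$. By Lemma~\ref{lem:LT}, the functions $L^X_{0,t}$ are bounded in some H\"older space $\mathcal C^\gamma$, $\gamma>0$, uniformly in $t$. By Besov duality, for any approximating sequence $(b_n)$, almost surely
\[
\sup_t\Big|\int_0^tb_n(X_r)dr-\int L^X_{0,t}\,db\Big|\leqslant C\,\|b_n-b\|_{\mathcal B^{-\gamma/2}_{1,\infty}}\sup_t\|L^X_{0,t}\|_{\mathcal C^\gamma}\longrightarrow0.
\]
So $X$ is a strong solution.

Let now $b\in\mathcal B^\beta_{p,\infty}$ be nonnegative. Then $G_1b$ is bounded, so $\sup_yb(D(y,1))<\infty$. The approximations $b^{1/n}\geqslant0$ show that $X-B$ is nondecreasing for any weak solution $X$. By Lemma~\ref{lem:LT}, $X$ has a continuous local time, and therefore $\int_0^tb^{1/n}(X_r)dr\to\int L^X_{0,t}\,db$. So $X$ is almost surely a solution in the sense of Definition~\ref{def:sol}, and Theorem~\ref{thm:wp}(b) applies.
\end{proof}

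\appendix
\section{A bound on Gaussian two-point densities}\label{app}

\begin{lemma}\label{lem:gauss}
Let $H\in(\frac13,\frac12)$ and $\lambda=\frac1H-1$. Let $N=\phi+\tilde B$, where $|\phi|+|\phi'|\leqslant P$ on $[1,2]$ and $P\geqslant1$. Denote by $p_u$ and $p_{u,v}$ the densities of $N_u$ and $(N_u,N_v)$. For $z\in(0,1]$ set
\[
\Box p_{u,v}(y,y')=p_{u,v}(y-z,y'-z)-p_{u,v}(y-z,y')-p_{u,v}(y,y'-z)+p_{u,v}(y,y').
\]
Then for all $y,y'\in\R$,
\begin{multline*}
\iint_{1<u<v<2}\Box p_{u,v}(y,y')\,du\,dv\geqslant c\,z^\lambda\,\one_{\{|y-y'|\leqslant4z\}}\int_1^2p_u(y)\,du\\
-CP^5\psi(y)\,z^2\big(z^{2/3}+|y-y'|\big)^{\lambda-2}.
\end{multline*}
\end{lemma}

\begin{proof}
Write $r=v-u$ and $w=y'-y$. We have
\[
p_{u,v}(y,y')=p_u(y)\,g_{\varsigma^2}(y'-\mu(y)),\qquad\mu(y)=\phi_v+\gamma(y-\phi_u),
\]
where $\gamma=\EE[\tilde B_u\tilde B_v]/\sigma_u^2$ and $\varsigma^2=\operatorname{Var}(\tilde B_v\mid\tilde B_u)\geqslant\sigma_r^2$. Since $k$ decreases on $(0,\infty)$, $\gamma\in[0,1]$. We use the identities
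\begin{gather*}
\EE\tilde B_{u,v}^2=r^{2H}-\int_0^\infty\big(k(v+a)-k(u+a)\big)^2da,\\
2(1-\gamma)\sigma_u^2=\EE\tilde B_{u,v}^2+\sigma_u^2-\sigma_v^2,\qquad\varsigma^2=\EE\tilde B_{u,v}^2-(1-\gamma)^2\sigma_u^2.
\end{gather*}
As $u\geqslant1$, the integral is at most $Cr^2$. It follows that
\[
1-\gamma\leqslant Cr^{2H},\qquad0\leqslant r^H-\varsigma\leqslant Cr^{3H},\qquad|\mu(y)-y|\leqslant C\,\Xi\,r^{2H},
\]
with $\Xi=P+|y-\phi_u|$.

For $a\in[\sigma_r,r^H]$, the derivatives of order $j\leqslant2$ of $(a,w)\mapsto g_{a^2}(w)$ are bounded by $Cr^{-(j+1)H}\psi_r(w)$. By \eqref{eq:psi}, moving $w$ by at most $|\mu(y)-y|$ costs a factor $C\,\Xi^2$. Also $\Xi^3(p_u(y)+|p_u'(y)|)\leqslant CP^5\psi(y)$. Therefore
\begin{align}
|p_{u,v}(y,y')-p_u(y)g_{r^{2H}}(w)|&\leqslant CP^5\psi(y)\,\psi_r(w),\label{eq:g1}\\
|\partial_y\partial_{y'}p_{u,v}(y,y')|&\leqslant CP^5\psi(y)\,r^{-3H}\psi_r(w).\label{eq:g2}
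\end{align}

Let $\Gamma_r(w)=2g_{r^{2H}}(w)-g_{r^{2H}}(w+z)-g_{r^{2H}}(w-z)$. Since $3H>1$, the integral $\int_0^\infty(g_{r^{2H}}(0)-g_{r^{2H}}(w))dr$ converges, and by scaling it equals $c|w|^\lambda$. By strict convexity and homogeneity of $|w|^\lambda$,
\[
\int_0^\infty\Gamma_r(w)\,dr=c\big(|w+z|^\lambda+|w-z|^\lambda-2|w|^\lambda\big)\geqslant c\,z^\lambda\one_{\{|w|\leqslant4z\}}.
\]
It remains to bound
\[
\int_1^2\!\int_0^\infty\big|\one_{\{u+r<2\}}\Box p_{u,u+r}(y,y')-p_u(y)\Gamma_r(w)\big|\,dr\,du.
\]
Let $r_*=z^{2/(3H)}$, so that $z\leqslant r_*^H\leqslant1$. We split the domain into three parts and omit the common factor $CP^5\psi(y)$.
\begin{itemize}
\item If $r\leqslant r_*$ and $u+r<2$, then \eqref{eq:g1} and the bound on $p_u'$ show that the integrand is at most $(1+zr^{-H})\psi_{r_*}(w)$. This part contributes at most $r_*\psi_{r_*}(w)$.
\item If $r\leqslant r_*$ and $u+r\geqslant2$, then $u\geqslant2-r_*$ and the integrand is at most $r^{-H}\psi_{r_*}(w)$. This part also contributes at most $r_*\psi_{r_*}(w)$.
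\item If $r>r_*$, then \eqref{eq:g2} and the bound on $g''$ show that each of the two terms is at most $z^2r^{-3H}\psi_r(w)$. The integral over $r>r_*$ is at most $Cz^2(r_*^H+|w|)^{\lambda-2}$.
\end{itemize}
Finally, $r_*=z^2r_*^{H(\lambda-2)}$, so $r_*\psi_{r_*}(w)\leqslant z^2(r_*^H+|w|)^{\lambda-2}$. As $r_*^H=z^{2/3}$, the lemma follows.
\end{proof}

\end{document}
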